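\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tubes}{\mathbb{T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}
\title{Incidences and unions of well-spaced lines in $\RR^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove the Szemer\'edi--Trotter bound for well-spaced tubes in every dimension. If $\tubes$ is a set of $\delta$-tubes in $\RR^n$ whose axes are $1/W$-separated, and $r\geq 2$ exceeds a constant multiple of $(\delta W^2)^{n-1}$, then at most $C_\eps\delta^{-\eps}W^2(\#\tubes)r^{-\frac{n+1}{n-1}}$ cubes of side $\delta$ meet $r$ of the tubes. This is sharp up to the factor $\delta^{-\eps}$, and extends the theorems of Guth, Solomon, and Wang for $n=2,3$. The proof combines a subharmonic Gram determinant with a strengthening of the Kakeya maximal inequality that counts two-rich points.
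\end{abstract}

\section{Introduction}\label{intro}
Our subject is the following conjecture, which is the $n$-dimensional form of an incidence theorem of Guth, Solomon, and Wang \cite{GSW}. By a $\delta$-tube we mean the $\delta$-neighborhood of a unit segment. The distance between two lines is $|x-x'|+|u\wedge u'|$, where $u,u'$ are their unit directions and $x,x'$ are their points nearest the origin. We write $P_r(\tubes)$ for the set of cubes of the grid $\delta\mathbb{Z}^n$ that meet at least $r$ tubes from $\tubes$.

\begin{conj}\label{mainConj}
For $n\geq 2$ and $\eps>0$ there are constants $C_0=C_0(n)$ and $C=C(n,\eps)$ with the following property. Let $1\leq W\leq\delta^{-1}$, and let $\tubes$ be a set of $\delta$-tubes in $B(0,1)\subset\RR^n$ whose axes are $W^{-1}$-separated. If $r\geq\max\big(2,\,C_0(\delta W^2)^{n-1}\big)$, then
\begin{equation}\label{mainBound}
\#P_r(\tubes)\leq C\delta^{-\eps}\,W^2(\#\tubes)\,r^{-\frac{n+1}{n-1}}.
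\end{equation}
\end{conj}

Apart from the factor $\delta^{-\eps}$, this cannot be improved. Consider the graphs of $t\mapsto a+t\theta$, with $a,\theta\in W^{-1}\mathbb{Z}^{n-1}\cap[0,1]^{n-1}$. For $Q\leq\min(W,(\delta W)^{-1})$, the rational times with denominator about $Q$ contribute about $Q^2(QW)^{n-1}$ points, each lying on about $(W/Q)^{n-1}$ lines. The lower bound on $r$ is also needed, since in this example $(\delta W^2)^{n-1}$ is the average number of tubes through a cube.

When $\#\tubes\sim W^{2(n-1)}$, the right side of \eqref{mainBound} is essentially $(\#\tubes)^{\frac{n}{n-1}}r^{-\frac{n+1}{n-1}}$. For $n=2$ and $n=3$ these are the main terms in the theorems of Szemer\'edi--Trotter \cite{ST} and Guth--Katz \cite{GK}. Guth, Solomon, and Wang \cite{GSW} proved Conjecture \ref{mainConj} for such families in these two dimensions (with $\delta^{-\eps}$ in place of $C_0$), using the high-low method. Fu, Gan, and Ren \cite{FGR} allowed more general spacing in the plane, and an estimate of the same kind is an ingredient in Ren and Wang's solution of the Furstenberg set problem \cite{RW}. The high-low method rests on an $L^2$ estimate, while $\frac{n+1}{n-1}<2$ once $n\geq 4$. To our knowledge, the conjecture was open in every dimension $n\geq4$.

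We prove Conjecture \ref{mainConj} for all $n$. It has the following consequence for unions.

\begin{cor}\label{unionCor}
Let $\tubes$ be as in Conjecture \ref{mainConj}, with $N=\#\tubes\sim W^{2(n-1)}$. If $P$ is a set of grid cubes and each tube meets at least $M$ cubes from $P$, then
\[
\#P\gtrsim_\eps\delta^{\eps}\min\big(NM,\ N^{1/2}M^{\frac{n+1}{2}},\ \delta^{1-n}M\big).
\]
In particular, $\big|\bigcup_{T\in\tubes}T\big|\gtrsim_\eps\delta^\eps\min(1,\delta^{n-1}N)$.
\end{cor}

In \cite{Za}, Zahl proved D.~Oberlin's conjecture on unions of lines by studying tubes that do not concentrate in balls of the space of lines. His hypothesis allows the lines to fill affine subspaces, so $\delta^{1-n}$ tubes may have a union of dimension only about $n/2$. Corollary \ref{unionCor} says that nothing is lost under the strongest ball condition compatible with the number of tubes. The Kakeya maximal inequality does not give this directly, since the directions may occupy only $W^{n-1}$ caps of radius $\delta$. We use the spacing in an essential way, and do not settle the conjecture of Guth and Zahl \cite{GZ} on general families obeying the polynomial Wolff axioms.

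The proof of Conjecture \ref{mainConj} uses a Kakeya estimate that remains informative when the tubes are much thinner than the gaps between their directions.

\begin{thm}\label{twoRich}
Let $n\geq2$ and $0<\delta\leq\sigma\leq1$. Let $\tubes$ be a set of $\delta$-tubes in $B(0,1)\subset\RR^n$ with $\sigma$-separated directions. Then
\begin{equation}\label{twoRichBound}
\int\Big(\sum_{T\in\tubes}\chi_T-1\Big)_+^{\frac{n}{n-1}}\leq C_n\,\frac{\delta}{\sigma}\,\log^2(2/\delta)\sum_{T\in\tubes}|T|.
\end{equation}
\end{thm}

For $\sigma=\delta$ this is the Kakeya maximal inequality. That inequality is known up to $\delta^{-\eps}$ in all dimensions, as a consequence of OpenAI's recent proof of the local smoothing conjecture \cite{OAI}; the set version in $\RR^3$ is due to Wang and Zahl \cite{WZ}. What we need is the gain $\delta/\sigma$. It says that a typical tube meets the others in only about $\sigma^{-1}$ cubes, up to logarithms. Tubes through a common point show that this gain is the correct one.

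In Section \ref{energySec} we prove Theorem \ref{twoRich}, together with a variant for well-spaced tubes, using a Monge--Amp\`ere energy. In Section \ref{detSec} we use a Gram determinant to prove \eqref{mainBound} when $r$ is comparable to the smallest value allowed. In Section \ref{proofSec} we combine these results by induction on scales.

\subsection{Attribution}
The idea of making time one coordinate of a three-dimensional parameter, and passing between times by an elliptic inequality for an energy, comes from \cite{OAI}; see the exposition \cite{Wa}. We use no result from these papers, and we make no claim of priority for Lemma \ref{superharmonic}. Bounding a determinant from above by Taylor expansion on clusters of points is the method of Bombieri and Pila \cite{BP}. Beyond standard facts, the only outside result we use is Zhu's solution \cite{Zhu} of the Dirichlet problem for Alesker's quaternionic Monge--Amp\`ere operator.

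\section{The Monge--Amp\`ere energy argument}\label{energySec}
Throughout, $d=n-1$, and implicit constants depend only on $n$ unless indicated. We represent a line by a pair $\ell=(a,\theta)\in\RR^d\times\RR^d$, write $\ell(t)=a+t\theta$, and call $\theta$ its slope. Let $\BB$ be the closed unit ball of $\RR^{2d}$. For a finite set of lines $L$, define
\[
\mu_{L,\delta}(\ell,t)=\#\{\ell'\in L\colon|\ell'(t)-\ell(t)|\leq\delta\},\qquad
I_r(L,\delta)=\sum_{\ell\in L}\big|\{t\in[0,1]\colon\mu_{L,\delta}(\ell,t)\geq r\}\big|.
\]
The main result of this section is the following.

\begin{prop}\label{energyProp}
Let $L\subset\BB$ be finite and let $0<150\delta\leq s\leq1$. Then
\begin{equation}\label{energyBound}
\sum_{\ell\in L}\int_0^1\big(\mu_{L,\delta}(\ell,t)-1\big)^{1/d}\,dt\lesssim\delta A\log(2/\delta)\,\#L,
\end{equation}
where $A=s^{-1}\log(2/\delta)$ if the slopes are $s$-separated, and $A=s^{-2}$ if $L$ is $s$-separated.
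\end{prop}

To each line we attach a small charge in $\RR^{3d}$, whose position depends on a parameter $z\in\RR^3$. We show that a certain energy of these charges is superharmonic in $z$; when $d=1$ it is the electrostatic energy. After the self-energy of the charges is subtracted, what remains is nonnegative, is large where lines collide, and is small at a value of $z$ where the charges are separated.

Let $\HH$ be the quaternions, with basis $e_0=1,e_1,e_2,e_3$. Identify $\RR^3$ with the imaginary quaternions, and $\RR^{3d}$ with the column vectors $x=(x_1,\ldots,x_d)\in\HH^d$ that have imaginary entries. Let $b_1,\ldots,b_{3d}$ be the standard basis of $\RR^{3d}$, and let $*$ denote conjugate transpose. For a real function $u$ on $\RR^{3d}$, put
\[
\nabla u=\sum_i(\partial_iu)\,b_i,\qquad Hu=\sum_{i,j}(\partial_i\partial_ju)\,b_ib_j^*.
\]
Then $Hu$ is a Hermitian $d\times d$ quaternionic matrix. Such a matrix $S$ has $d$ real eigenvalues, and their product is the Moore determinant $\det S$. This is a polynomial in the entries, it is monotone on positive semidefinite matrices, and $\det(B^*SB)=\det(B^*B)\det S$. Its derivative at $S>0$ in the direction $S'$ is $(\det S)\re\tr(S^{-1}S')$. See \cite{Al} for these facts.

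The matrix $Hu$ is the linear function of $D^2u$ that sends $\xi\otimes\xi$ to $\xi\xi^*$. Hence $D^2u\geq0$ implies $Hu\geq0$, and $\tr Hu=\Delta u$. Checking on the tensors $\xi\otimes\xi$ also gives
\begin{equation}\label{quadForm}
v^*(Hu)v=\sum_{\alpha=0}^3\partial^2_{\im(ve_\alpha)}u,\qquad v\in\HH^d.
\end{equation}

We need two examples. If $u=\sum_m g(x_m)$, then $Hu$ is diagonal with entries $\Delta g(x_m)$; in particular $H|x|^2=6I$. If $u=w(|x|)$, then at $|x|=s$ the eigenvalues of $Hu$ are $3w'/s$ (with multiplicity $d-1$) and $(s^2w')'/s^2$. It follows that there is a constant $c_d>0$ with the following property. If $g\geq0$ is smooth, radial, and equal to a positive constant near $0$, then
\begin{equation}\label{radial}
w_g(x)=-\int_{|x|}^1\Big(c_d\int_{B(0,s)}g\Big)^{1/d}\frac{ds}{s^2}
\end{equation}
is smooth, $Hw_g\geq0$, and $\det Hw_g=g$.

For a function $U$ on $\HH^d$, define $\tilde HU$ in the same way using all $4d$ real coordinates. Thus $v^*(\tilde HU)v$ is the Laplacian of $\HH\ni h\mapsto U(q+vh)$ at $h=0$. The next result is a special case of the main theorem of \cite{Zhu}.

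\begin{thm}\label{zhu}
Let $D\subset\HH^d$ be a bounded smooth domain with a defining function $\varrho$ such that $\tilde H\varrho>0$ on $\overline D$. For each positive $f\in C^\infty(\overline D)$ there is a unique $U\in C^\infty(\overline D)$ with $\tilde HU>0$, $\det\tilde HU=f$, and $U|_{\partial D}=0$.
\end{thm}

\begin{lem}\label{dirichlet}
Let $\Omega\subset\RR^{3d}$ be a ball.
\begin{itemize}
\item[(i)] For each positive $f\in C^\infty(\overline\Omega)$ there is $u\in C^\infty(\overline\Omega)$ with $Hu>0$, $\det Hu=f$, and $u|_{\partial\Omega}=0$.
\item[(ii)] Let $u,v\in C^2(\overline\Omega)$ satisfy $Hu,Hv\geq0$ and $\det Hu\geq\det Hv$. If $u\leq v$ on $\partial\Omega$, then $u\leq v$ on $\Omega$.
\end{itemize}
\end{lem}
\begin{proof}
(i) After a translation, no $x_m$ vanishes on $\overline\Omega$. Define $\pi\colon\HH^d\to\RR^{3d}$ by $\pi(q)_m=\bar q_me_1q_m$. Over $\overline\Omega$ this is a submersion. Its fibers are the orbits of the torus acting by $q_m\mapsto\exp(e_1s_m)q_m$, and this action preserves $\det\tilde H$. We have
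\[
\pi(q+vh)_m=\pi(q)_m+2\im(\bar q_me_1v_mh)+\bar h(\bar v_me_1v_m)h.
\]
The last term is harmonic in $h$, because $\sum_{\alpha=0}^3\bar e_\alpha pe_\alpha=0$ for imaginary $p$. So \eqref{quadForm} gives
\[
\tilde H(u\circ\pi)=B^*\big((Hu)\circ\pi\big)B,\qquad B=\operatorname{diag}(2\bar q_me_1).
\]
In particular, the pullback of the quadratic defining function of $\Omega$ shows that Theorem \ref{zhu} applies to $D=\pi^{-1}(\Omega)$. Solve with right side $(f\circ\pi)\prod_m4|q_m|^2$. By uniqueness the solution is torus invariant, so it equals $u\circ\pi$, and this $u$ has the required properties.

(ii) Let $\kappa>0$. At an interior maximum of $u+\kappa|x|^2-v$ we would have $Hu+6\kappa I\leq Hv$, and so $\det Hu<\det Hv$. Thus the maximum is on the boundary. Let $\kappa\to0$.
\end{proof}

The following lemma is the reason for using quaternions. The point is that the left side of \eqref{parts} is real.

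\begin{lem}\label{partsLem}
Let $u\in C^\infty(\overline\Omega)$ with $Hu>0$. Put $\Sigma=(\det Hu)(Hu)^{-1}$, and let $\mathcal Pg=\re\tr(\Sigma\,Hg)$ be the linearization of $\det H$ at $u$. If $f,g\in C^\infty(\overline\Omega)$ are real and $f|_{\partial\Omega}=0$, then
\begin{equation}\label{parts}
\int_\Omega(\nabla f)^*\,\Sigma\,\nabla g=-\int_\Omega f\,\mathcal Pg.
\end{equation}
\end{lem}
\begin{proof}
Write $S=Hu$. Then
\[
\partial_i\Sigma=(\det S)\big[\re\tr(S^{-1}\partial_iS)\,S^{-1}-S^{-1}(\partial_iS)S^{-1}\big].
\]
We claim that $\sum_ib_i^*\,\partial_i\Sigma=0$. For fixed $S$ this expression is linear in $D^3u$, so it suffices to consider $D^3u=\xi^{\otimes3}$. In that case $\partial_iS=\xi_i\,\xi\xi^*$, where $\xi=\sum\xi_ib_i$. The number $\xi^*S^{-1}\xi$ is real and equals $\re\tr(S^{-1}\xi\xi^*)$. Both terms in the bracket therefore contribute $(\xi^*S^{-1}\xi)\,\xi^*S^{-1}$, and the claim follows.

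Integrating by parts, the left side of \eqref{parts} is $-\int f\sum_{i,j}(b_i^*\Sigma b_j)\,\partial_i\partial_jg$. Conjugating the sum interchanges $i$ and $j$, so it is real, and it equals $\mathcal Pg$.
\end{proof}

We now define the energy. Fix a nonempty finite set $L\subset\BB$ and $0<\delta\leq1/50$. Choose a smooth radial function $\varphi_0\geq0$ on $\RR^{3d}$ that is supported in $B(0,12)$, equals its maximum on $B(0,6)$, and satisfies $c_d\int\varphi_0=1$. Put $\varphi(x)=\delta^{-3d}\varphi_0(x/\delta)$ and $w=w_\varphi$. Then $w(x)=1-|x|^{-1}$ for $|x|\geq12\delta$, and $-|x|^{-1}\leq w(x)\leq0$ for $|x|\leq1$.

For $\ell=(a,\theta)\in L$ and $z\in\RR^3$ with $|z|<5$, set
\[
q_\ell(z)=ae_1+\theta z\in\RR^{3d},\qquad\varphi_\ell=\varphi(\,\cdot-q_\ell(z)),\qquad f_z=1+\sum_{\ell\in L}\varphi_\ell.
\]
Let $\Omega=B(0,7)$, which contains each ball $B(q_\ell(z),1)$. Let $u_z$ be the solution from Lemma \ref{dirichlet} with right side $f_z$. It is unique, and it is nonpositive because it is subharmonic. Since $\mathcal P$ is uniformly elliptic, the implicit function theorem shows that $u_z$ depends smoothly on $z$. Define
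\[
G(z)=\int_\Omega(-u_z)f_z-E\,\#L,\qquad\text{where }E=\int(-w)\varphi.
\]

\begin{lem}\label{superharmonic}
$G$ is superharmonic.
\end{lem}
\begin{proof}
Write $u=u_z$ and $f=f_z$, and use a subscript $\alpha\in\{1,2,3\}$ for the derivative in $z_\alpha$. We have $\mathcal Pu=d\cdot f$ and $\mathcal Pu_\alpha=f_\alpha$, and both $u$ and $u_\alpha$ vanish on $\partial\Omega$. By Lemma \ref{partsLem}, $\mathcal P$ is symmetric on such functions, so $\int u_\alpha f=\frac1d\int uf_\alpha$. Hence $G_\alpha=-\frac{d+1}{d}\int uf_\alpha$, and
\[
\Delta G=\tfrac{d+1}{d}(X_1-X_2),\qquad X_1=-\sum_\alpha\int u_\alpha f_\alpha,\qquad X_2=\sum_\alpha\int uf_{\alpha\alpha}.
\]
Let $\theta_\ell$ be the slope of $\ell$. Differentiating $\varphi_\ell$ in $z_\alpha$ is the same as applying $-\partial_{\theta_\ell e_\alpha}$. Integration by parts and \eqref{quadForm} give
\[
X_2=\sum_\ell\int\varphi_\ell\;\theta_\ell^*(Hu)\theta_\ell,\qquad
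X_1=-\sum_\ell\int\varphi_\ell\re(\theta_\ell^*Y),\qquad\text{where }Y=\sum_\alpha(\nabla u_\alpha)\bar e_\alpha.
\]
By Lemma \ref{partsLem}, the numbers $\beta_{\alpha\gamma}=\int(\nabla u_\alpha)^*\Sigma\nabla u_\gamma$ form a real symmetric matrix with trace $X_1$. Therefore
\[
\int Y^*\Sigma Y=\sum_{\alpha,\gamma}\beta_{\alpha\gamma}\,e_\alpha\bar e_\gamma=X_1.
\]
Since $\sum_\ell\varphi_\ell\leq f=\det Hu$, Cauchy--Schwarz yields
\[
X_1\leq X_2^{1/2}\Big(\sum_\ell\int\varphi_\ell\;Y^*(Hu)^{-1}Y\Big)^{1/2}\leq X_2^{1/2}X_1^{1/2}.
\]
Thus $X_1\leq X_2$.
\end{proof}

\begin{lem}\label{twoSided}
We have $G\geq0$. Moreover:
\begin{itemize}
\item[(i)] If $t\in[0,1]$ and $|z-te_1|\leq\delta$, then $G(z)\gtrsim\delta^{-1}\sum_\ell(\mu_{L,\delta}(\ell,t)-1)^{1/d}$.
\item[(ii)] Let $50\delta\leq s\leq1$. If the points $\ell(0)$ are $s$-separated, then $G(0)\lesssim s^{-1}\log(2/s)\,\#L$. If $L$ is $s$-separated, then $G(e_2)\lesssim s^{-2}\,\#L$.
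\end{itemize}
\end{lem}
\begin{proof}
Fix $z$ and $\ell$, and let $m$ be the number of $\ell'\neq\ell$ with $|q_{\ell'}(z)-q_\ell(z)|\leq3\delta$. The function $\psi(x)=\varphi(4x)$ satisfies $\psi(x)\leq\varphi(x-y)$ whenever $|y|\leq3\delta$. So $f_z\geq g(\cdot-q_\ell(z))$, where $g=\varphi+m\psi$. Lemma \ref{dirichlet}(ii) on $B(q_\ell(z),1)$ gives $u_z\leq w_g(\cdot-q_\ell(z))$. On the support of $\varphi$, formula \eqref{radial} shows that
\[
w-w_g\geq\int_{12\delta}^1\big[(1+4^{-3d}m)^{1/d}-1\big]\frac{ds}{s^2}\gtrsim\frac{m^{1/d}}{\delta}.
\]
Hence $\int(-u_z)\varphi_\ell-E\gtrsim\delta^{-1}m^{1/d}$. Summing over $\ell$ proves that $G\geq0$. It also proves (i), since in that case $m\geq\mu_{L,\delta}(\ell,t)-1$.

For (ii) we construct a subsolution. Let $z_0=0$ in the first case and $z_0=e_2$ in the second. The points $q_\ell=q_\ell(z_0)$ are $s$-separated. Let $\chi$ be a standard cutoff that equals $1$ on $B(0,s/4)$ and is supported in $B(0,s/2)$. On the annulus between these balls $w=1-|x|^{-1}$, so $H(\chi w)\geq-Cs^{-3}I$ there.

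For $y=y_1e_1+y_2e_2+y_3e_3$, define
\[
h(y)=s^{-1}\log(s^2+y_2^2+y_3^2)\quad\text{if }z_0=0,\qquad
h(y)=s^{-2}(s^2+y_3^2)^{1/2}\quad\text{if }z_0=e_2.
\]
In both cases $\Delta h\geq0$. We also have $\Delta h\gtrsim s^{-3}$ within distance $s$ of $\RR e_1+\RR z_0$, and this set contains every entry of every $q_\ell$. Let $A_0$ be $s^{-1}\log(2/s)$ or $s^{-2}$, respectively. For suitable constants, $v_0=C'\sum_mh(x_m)-C''A_0$ has these properties:
\[
Hv_0\geq0,\qquad Hv_0\geq Cs^{-3}I\ \text{ on each }B(q_\ell,s/2),\qquad 0\leq-v_0\lesssim A_0\ \text{ on }\Omega.
\]
Put
\[
v=v_0+\sum_\ell(\chi w)(\cdot-q_\ell)+|x|^2-49.
\]
Then $v\leq0$ on $\overline\Omega$. We have $Hv\geq6I+Hw(\cdot-q_\ell)$ on $B(q_\ell,s/4)$, which contains the support of $\varphi_\ell$, and $Hv\geq6I$ elsewhere. So $\det Hv\geq f_{z_0}$, and Lemma \ref{dirichlet}(ii) gives $v\leq u_{z_0}$. Finally, $\int(-v)\varphi_\ell\leq E+O(A_0)$ and $\int_\Omega(-v)\lesssim A_0+\#L$. Thus $G(z_0)\lesssim A_0\,\#L$.
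\end{proof}

\begin{proof}[Proof of Proposition \ref{energyProp}]
Let $\mathcal N\subset\RR^3$ be the solid cylinder of radius $\delta$ around the segment $[0,1]e_1$. We claim that
\begin{equation}\label{transfer}
\frac1{|\mathcal N|}\int_{\mathcal N}G\lesssim\log(2/\delta)\,G(z_0)\qquad\text{whenever }|z_0|\leq1.
\end{equation}
On $B(0,4)$, the nonnegative superharmonic function $G$ is a nonnegative harmonic function plus a positive superposition of Green functions $\mathcal G(\cdot,y)$. For the harmonic function, and for $\mathcal G(\cdot,y)$ with $|y|>3$, the bound \eqref{transfer} follows from Harnack's inequality. If $|y|\leq3$, then $\mathcal G(z_0,y)\gtrsim1$, while the average of $|z-y|^{-1}$ over $z\in\mathcal N$ is $O(\log(2/\delta))$. This proves \eqref{transfer}.

Combining \eqref{transfer} with Lemma \ref{twoSided} gives \eqref{energyBound} when $L$ is separated. It also gives \eqref{energyBound}, with $A=s^{-1}\log(2/\delta)$, when the points $\ell(0)$ are $s/3$-separated.

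Suppose instead that the slopes are $s$-separated. Replace $\ell=(a,\theta)$ by $\tilde\ell=\frac13(\theta,a-\theta)\in\BB$. The points $\tilde\ell(0)$ are $s/3$-separated. With $t'=1/(1+t)$ we have $\tilde\ell(t')=\frac{t'}{3}\ell(t)$, and so $\mu_{\tilde L,\delta}(\tilde\ell,t')\geq\mu_{L,\delta}(\ell,t)$. The result follows by changing variables.
\end{proof}

Here is the form of Proposition \ref{energyProp} that will be used in Section \ref{proofSec}.

\begin{cor}\label{localCor}
Let $\delta,s,\rho\in(0,1]$.
\begin{itemize}
\item[(i)] If $L\subset\BB$ is $s$-separated, then $I_2(L,\delta)\lesssim\delta s^{-2}\log(2/\delta)\,\#L$.
\item[(ii)] Let $J=[t_0,t_0+\rho]$. Let $S$ be a set of lines whose slopes are $s$-separated and have norm at most $1$, and whose positions $\ell(t_0)$ lie in a ball of radius $4\rho$. Then
\[
\sum_{\ell\in S}\big|\{t\in J\colon\mu_{S,\delta}(\ell,t)\geq2\}\big|\lesssim\delta s^{-1}\log^2(2/\delta)\,\#S.
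\]
\end{itemize}
\end{cor}
\begin{proof}
Part (i) is trivial if $s<150\delta$, and otherwise follows from Proposition \ref{energyProp}. Part (ii) is trivial if $s<150\delta/\rho$, since the left side is at most $\rho\,\#S$. Otherwise, translate, and then dilate time by $1/\rho$ and space by $1/(5\rho)$. The new lines lie in $\BB$ and have $s/5$-separated slopes. Apply Proposition \ref{energyProp} with thickness $\delta/(5\rho)$.
\end{proof}

To pass from tubes to graphs, fix a set $\mathcal E$ of $4n$ unit vectors in $\RR^n$, any $n$ of which are linearly independent. By compactness there is $c>0$ such that each unit vector $u$ satisfies $|u\cdot e|<c$ for at most $n-1$ vectors $e\in\mathcal E$. Let $\tubes_e$ consist of the tubes whose direction $u$ satisfies $|u\cdot e|\geq c$. By averaging over $e$,
\begin{equation}\label{charts}
\text{among any $m$ tubes, at least $3m/4$ belong to a common }\tubes_e.
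\end{equation}
Use $t(x)=(2+x\cdot e)/4$ as time, and a small multiple of the projection of $x$ to $e^\perp$ as position. Then $B(0,1)$ lies in $\{1/4\leq t\leq3/4\}$, and the axes of the tubes in $\tubes_e$ become a set of lines $L_e\subset\BB$. Distances between axes and between directions are comparable to distances between the corresponding lines and slopes.

\begin{proof}[Proof of Theorem \ref{twoRich}]
We may assume that $\delta$ is small. Suppose first that $\sigma\geq C\delta$, with $C$ large. If $x$ lies in $m\geq2$ tubes, then by \eqref{charts} it lies in $m_e$ tubes from some $\tubes_e$, where $m-1\leq3(m_e-1)$. Writing $\ell_T\in L_e$ for the axis of $T$, we have
\[
(m_e-1)^{1+1/d}\leq\sum_{T\in\tubes_e}\chi_T(x)\big(\mu_{L_e,C'\delta}(\ell_T,t(x))-1\big)^{1/d}.
\]
Each time slice of $T$ has measure $O(\delta^d)$, so \eqref{twoRichBound} follows on integrating and applying Proposition \ref{energyProp}.

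If $\delta\leq\sigma<C\delta$, split $\tubes$ into $O(1)$ families with $C\delta$-separated directions. For each family, the previous case gives $\int(\sum\chi_T)^{n/(n-1)}\lesssim\log^2(2/\delta)\sum|T|$. Now use the triangle inequality.
\end{proof}

\section{The determinant argument}\label{detSec}
Section \ref{energySec} does not yet give the exponent of $r$ in \eqref{mainBound}. The missing factor $r^{-1/d}$ comes from the next proposition, which shows that well-spaced lines rarely exceed their expected density.

\begin{prop}\label{detProp}
There is a constant $C_*=C_*(n)$ with the following property. Let $W\geq1$ and $\rho>0$, and let $L\subset\BB$ be $W^{-1}$-separated. If $r\geq C_*\max\big(1,(\rho W^2)^d\big)$, then
\[
I_r(L,\rho)\lesssim r^{-1/d}\log(2W)\,\#L.
\]
\end{prop}

It is convenient to count with cubes. Tile $\RR^d$ by half-open cubes of diameter $\rho$. Call a cube \emph{heavy} at time $t$ if it contains $\ell(t)$ for at least $c_1r$ lines $\ell\in L$, where $c_1=c_1(n)>0$ is small. Let $h(t)$ be the number of lines for which $\ell(t)$ lies in a heavy cube.

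\begin{lem}\label{heavy}
$I_r(L,\rho)\lesssim\int_0^1h(t)\,dt$.
\end{lem}
\begin{proof}
Fix $t$. Given a cube $q$, let $q^*$ contain the most points $\ell(t)$ among the $O(1)$ cubes within distance $\rho$ of $q$. Then $q^*$ contains at least as many points as $q$. If some $\ell(t)\in q$ has $\mu_{L,\rho}(\ell,t)\geq r$, then $q^*$ is heavy. Each cube occurs as $q^*$ for $O(1)$ cubes $q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{detProp}]
Let $k=C_1W^2$, with $C_1=C_1(n)$ large. Let $\nu$ be the uniform probability measure on $B(0,2)\subset\RR^d$. For $\ell=(a,\theta)\in L$ and $z\in\mathbb C$, define $v_\ell(z)\in L^2(\nu)$ by
\[
v_\ell(z)(\xi)=\exp\Big(ik\big(-\xi\cdot a+\tfrac z2|\xi-\theta|^2\big)\Big).
\]
Let $\Gamma(z)$ be the Gram matrix of these vectors, so that $\det\Gamma(z)=\|\bigwedge_\ell v_\ell(z)\|^2$. The wedge product is holomorphic in $z$, and has norm at most $1$ when $\im z\geq0$. Therefore
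\begin{equation}\label{poisson}
\log\det\Gamma(i)\leq\frac1\pi\int_\RR\frac{\log\det\Gamma(t)}{1+t^2}\,dt\leq\frac1{2\pi}\int_0^1\log\det\Gamma(t)\,dt.
\end{equation}

We first bound $\Gamma(i)$ from below. Its $(\ell,\ell')$ entry is
\[
\frac{e^{-k|\theta-\theta'|^2/4}}{|B(0,2)|}\int_{B(0,2)}e^{-k|\xi-(\theta+\theta')/2|^2}e^{-ik\xi\cdot(a-a')}\,d\xi.
\]
The integral over all of $\RR^d$ has modulus $(\pi/k)^{d/2}e^{-k|a-a'|^2/4}$, and the part outside $B(0,2)$ is at most $(2\pi/k)^{d/2}e^{-k/2}$. So with $\gamma=(\pi/k)^{d/2}/|B(0,2)|$, the entry has modulus
\[
\gamma\big(e^{-k|\ell-\ell'|^2/4}+O(e^{-k/2})\big).
\]
The set $L$ is $W^{-1}$-separated and has $O(W^{2d})$ elements. If $C_1$ is large, the diagonal entries are thus at least $3\gamma/4$, and the other entries in each row have total modulus at most $\gamma/4$. Hence $\Gamma(i)\geq\frac\gamma2I$, and
\begin{equation}\label{lowerDet}
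-\log\det\Gamma(i)\lesssim\log(2W)\,\#L.
\end{equation}

For real $t$ we have
\[
v_\ell(t)(\xi)=e^{-ik\xi\cdot\ell(t)}\,e^{ikt|\xi|^2/2}\,e^{ikt|\theta|^2/2}.
\]
So $\det\Gamma(t)$ is the Gram determinant of the unit vectors $e^{-ik\xi\cdot\ell(t)}$. By Fischer's inequality, it is at most the product over cubes of the Gram determinants of the vectors belonging to each cube. Each factor is at most $1$.

Consider a heavy cube containing $m$ points. We may translate its center to the origin, so that $|k\xi\cdot\ell(t)|\leq k\rho$. Let $p=\lfloor(m/2)^{1/d}\rfloor$. If $C_*$ is large, then $p\geq\max(2,e^2k\rho)$. By Taylor's theorem, each of the $m$ vectors lies within $(k\rho)^p/p!\leq e^{-p}$ of the space of polynomials of degree less than $p$. This space has dimension at most $m/2$. Hence the $\lceil m/2\rceil$ smallest eigenvalues of their Gram matrix have sum at most $me^{-2p}$, and the remaining ones have sum at most $m$. By the AM--GM inequality, the determinant is at most
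\[
(2e^{-2p})^{m/2}\,3^{m/2}\leq e^{-pm/2}.
\]
As $p\gtrsim r^{1/d}$, we conclude that $-\log\det\Gamma(t)\gtrsim r^{1/d}h(t)$. The proposition now follows from \eqref{poisson}, \eqref{lowerDet}, and Lemma \ref{heavy}.
\end{proof}

\section{Proof of Conjecture \ref{mainConj}}\label{proofSec}
We first prove the conjecture for graphs.

\begin{prop}\label{graphProp}
Let $\eps>0$ and $1\leq W\leq\delta^{-2}$, and let $L\subset\BB$ be $W^{-1}$-separated. If $r\geq\max\big(2,C_*(\delta W^2)^d\big)$, then
\[
I_r(L,\delta)\lesssim_\eps\delta^{1-\eps}W^2r^{-2/d}\,\#L.
\]
\end{prop}

The plan is to work on time intervals of length $\rho$, where $\rho$ is roughly the largest scale to which Proposition \ref{detProp} applies. On each interval, Corollary \ref{localCor} bounds the collisions at scale $\delta$ in terms of the angle $\phi$ at which nearby lines cluster. Clusters with large $\phi$ are rare by Proposition \ref{detProp}. Clusters with small $\phi$ are rare by induction.

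\begin{proof}
We may assume that $\eps\leq1$ and $r\leq\#L$, so that $r\lesssim W^{2d}$. If $\delta$ is bounded below in terms of $\eps$, the result follows from $I_r\leq\#L$.

Let $\delta_0$ be sufficiently small depending on $n$ and $\eps$, and put $K=\delta_0^{-\eps/4}$ and $\lambda=\log(1/\delta_0)$. We prove by induction on $m=0,1,\ldots,\lceil8/\eps\rceil$ that
\begin{equation}\label{induction}
I_r(L,\delta)\leq\lambda^{10(m+1)}K^2\,\delta W^2r^{-2/d}\,\#L
\end{equation}
whenever $\delta_0\leq\delta\leq1$, $1\leq W\leq K^m$, the set $L\subset\BB$ is $W^{-1}$-separated, and $r\geq\max(2,C_*(\delta W^2)^d)$. The last value of $m$, with $\delta=\delta_0$, gives the proposition. Note that $\log(2W)\lesssim\lambda$, and that a factor $\lambda$ absorbs any implicit constant.

If $r\leq K^d$, then \eqref{induction} follows from Corollary \ref{localCor}(i). This includes the case $m=0$. Assume now that $K^d<r\leq\#L$, and set
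\[
r'=\lceil r/\lambda^2\rceil,\qquad\rho^{-1}=\lceil\lambda^3W^2r^{-1/d}\rceil.
\]
Then $r'$ exceeds any given constant, and
\begin{equation}\label{rhoChoice}
\rho W^2\sim\lambda^{-3}r^{1/d},\qquad r'\geq C_*(10\rho W^2)^d.
\end{equation}
If $\rho\leq\delta$, then Proposition \ref{detProp} gives
\[
I_r(L,\delta)\lesssim\lambda r^{-1/d}\#L\lesssim\lambda^4\delta W^2r^{-2/d}\#L,
\]
and we are done. So suppose that $\rho>\delta$.

\medskip
\noindent\emph{Step 1: the clustering angle.}
Divide $[0,1]$ into intervals $J=[t_J,t_J+\rho]$. For $\ell\in L$ with slope $\theta$, let
\[
N_J(\ell,\phi)=\#\{\ell'\in L\colon|\ell'(t_J)-\ell(t_J)|\leq8\rho,\ |\theta'-\theta|\leq\phi\}.
\]
The lines counted here lie within $O(\rho+\phi)$ of $\ell$. Since $r\lesssim W^{2d}$, the spacing of $L$ gives
\[
N_J(\ell,\lambda\rho)\lesssim1+(\lambda\rho W)^{2d}\lesssim1+\lambda^{-4d}r,
\]
and hence $N_J(\ell,\lambda\rho)<r'$. Let $L_{J,\phi}$ be the set of $\ell$ for which $\phi$ is the least power of $2$ with $N_J(\ell,\phi)\geq r'$. Only the $O(\lambda)$ values of $\phi$ in $(\lambda\rho,2]$ can occur.

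\medskip
\noindent\emph{Step 2: collisions during one interval.}
Fix $J$. Join two lines of $L_{J,\phi}$ by an edge if their positions at time $t_J$ are within $8\rho$ and their slopes are within $\phi/2$. This graph has maximum degree less than $r'$, so it has a proper coloring with $r'$ colors. Use disjoint sets of colors for different $\phi$. The total number of colors is $O(\lambda r')$, which is at most $c_1r/2$.

Tile $\RR^d$ by cubes of diameter $\delta$, and consider a heavy cube at a time $t\in J$. Any two of its lines are within $3\rho$ of each other at time $t_J$. So each of its lines has $N_J(\ell,2)\geq c_1r\geq r'$, and has received a color. At least half of these lines therefore share their color with another line in the same cube.

Cover $\RR^d$ by boundedly overlapping balls of radius $4\rho$, so that any two points at distance at most $3\rho$ lie in a common ball. Consider the lines of one color in $L_{J,\phi}$ whose positions at time $t_J$ lie in one such ball. Their slopes are $\phi/2$-separated, so Corollary \ref{localCor}(ii) applies to them. Summing over balls, colors, and intervals, and using Lemma \ref{heavy}, we obtain
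\begin{equation}\label{afterColoring}
I_r(L,\delta)\lesssim\lambda^2\sum_\phi\frac\delta\phi\sum_J\#L_{J,\phi}.
\end{equation}

\medskip
\noindent\emph{Step 3: counting the clusters.}
Let $\ell\in L_{J,\phi}$. Since $\phi\geq8\rho$, there are at least $r'$ lines $\ell'\in L$ with
\begin{equation}\label{cluster}
|\ell'-\ell|\leq3\phi\qquad\text{and}\qquad|\ell'(t)-\ell(t)|\leq10\rho\ \text{ for all }t\in J.
\end{equation}
Suppose first that $\phi\geq1/(4K)$. By \eqref{cluster}, \eqref{rhoChoice}, and Proposition \ref{detProp},
\[
\frac\delta\phi\sum_J\#L_{J,\phi}\leq\frac{\delta}{\phi\rho}\,I_{r'}(L,10\rho)\lesssim\frac{K\delta}{\rho}\,\lambda\,(r')^{-1/d}\#L\lesssim\lambda^6K\,\delta W^2r^{-2/d}\#L.
\]

Suppose next that $\phi<1/(4K)$. Cover $\RR^{2d}$ by boundedly overlapping balls $B$ of radius $4\phi$, so that every ball of radius $3\phi$ lies in one of them. Let $L_B\subset\BB$ be the image of $L\cap B$ under the translation and dilation that takes $B$ to $\BB$. Put
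\[
W'=4\phi W\leq K^{m-1},\qquad\delta'=\frac{10\rho}{4\phi}\in[\delta_0,1].
\]
The set $L_B$ is $1/W'$-separated, and \eqref{cluster} gives
\[
\rho\sum_J\#L_{J,\phi}\leq\sum_BI_{r'}(L_B,\delta').
\]
If $W'<1$, then $\#L_B<r'$ and the right side vanishes. Otherwise, $\delta'(W')^2=40\phi\rho W^2\leq10\rho W^2$, so by \eqref{rhoChoice} the induction hypothesis applies to $L_B$ with parameters $\delta'$, $W'$, and $r'$. It gives
\[
\frac\delta\phi\sum_J\#L_{J,\phi}\lesssim\frac{\delta}{\phi\rho}\,\lambda^{10m}K^2\,\phi\rho W^2(r')^{-2/d}\sum_B\#L_B\lesssim\lambda^{10m+4}K^2\,\delta W^2r^{-2/d}\#L.
\]
Inserting these two bounds into \eqref{afterColoring} and summing over the $O(\lambda)$ values of $\phi$, we obtain \eqref{induction}.
\end{proof}

\begin{proof}[Proof of Conjecture \ref{mainConj}]
We may assume that $\delta$ is small. Use the families $\tubes_e$ and $L_e$ from Section \ref{energySec}. Each $L_e$ is $(C'W)^{-1}$-separated. Let $r''=\lceil3r/4\rceil\geq2$.

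By \eqref{charts}, each cube in $P_r(\tubes)$ meets at least $r''$ tubes from some $\tubes_e$. If $\ell$ is the axis of one of these tubes, then $\mu_{L_e,C'\delta}(\ell,t)\geq r''$ for all $t$ within $\delta$ of the time coordinate of the center of the cube. A given pair $(\ell,t)$ arises in this way from $O(1)$ cubes. Thus
\[
r\,\delta\,\#P_r(\tubes)\lesssim\sum_{e\in\mathcal E}I_{r''}(L_e,C'\delta).
\]
If $C_0$ is large enough, Proposition \ref{graphProp} applies to each term. We get
\[
\#P_r(\tubes)\lesssim_\eps\delta^{-\eps}W^2(\#\tubes)\,r^{-1-2/d},
\]
which is \eqref{mainBound}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{unionCor}]
Apply \eqref{mainBound} with $\eps/d$ in place of $\eps$, and sum over dyadic multiplicities. For $r\geq\max(2,C_0(\delta W^2)^d)$, the cubes in $P_r(\tubes)$ account for $O_\eps(\delta^{-\eps/d}W^2Nr^{-2/d})$ incidences between tubes and cubes. This is at most $NM/2$ if we take
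\[
r=C_\eps\max\big(1,\ \delta^{-\eps}W^dM^{-d/2},\ (\delta W^2)^d\big)
\]
with $C_\eps$ large. The cubes in $P$ have at least $NM$ incidences in total, so $\#P\geq NM/(2r)$. Since $N\sim W^{2d}$, this is the first claim. For the second, let $P$ be the set of all cubes that meet a tube, and take $M\sim\delta^{-1}$. Then $|\bigcup T|\gtrsim\delta^n\#P$, and the middle term of the minimum is comparable to the geometric mean of the other two.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al}
S.~Alesker.
\newblock Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables.
\newblock {\em Bull. Sci. Math.}, 127:1--35, 2003.

\bibitem{BP}
E.~Bombieri and J.~Pila.
\newblock The number of integral points on arcs and ovals.
\newblock {\em Duke Math. J.}, 59:337--357, 1989.

\bibitem{FGR}
Y.~Fu, S.~Gan, and K.~Ren.
\newblock An incidence estimate and a Furstenberg type estimate for tubes in $\RR^2$.
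\newblock {\em J. Fourier Anal. Appl.}, 28, 2022.

\bibitem{GK}
L.~Guth and N.~H. Katz.
\newblock On the Erd\H{o}s distinct distances problem in the plane.
\newblock {\em Ann. of Math.}, 181:155--190, 2015.

\bibitem{GSW}
L.~Guth, N.~Solomon, and H.~Wang.
\newblock Incidence estimates for well spaced tubes.
\newblock {\em Geom. Funct. Anal.}, 29:1844--1863, 2019.

\bibitem{GZ}
L.~Guth and J.~Zahl.
\newblock Polynomial Wolff axioms and Kakeya-type estimates in $\RR^4$.
\newblock {\em Proc. London Math. Soc.}, 117:192--220, 2018.

\bibitem{OAI}
OpenAI.
\newblock Manuscript on the local smoothing conjecture for the wave equation in all dimensions, 2026.

\bibitem{RW}
K.~Ren and H.~Wang.
\newblock Furstenberg sets estimate in the plane.
\newblock arXiv:2308.08819, 2023.

\bibitem{ST}
E.~Szemer\'edi and W.~T. Trotter.
\newblock Extremal problems in discrete geometry.
\newblock {\em Combinatorica}, 3:381--392, 1983.

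\bibitem{WZ}
H.~Wang and J.~Zahl.
\newblock Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions.
\newblock arXiv:2502.17655, 2025.

\bibitem{Wa}
X.~Wang.
\newblock OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective.
\newblock arXiv:2611.30274, 2026.

\bibitem{Za}
J.~Zahl.
\newblock Unions of lines in $\RR^n$.
\newblock {\em Mathematika}, 69, 2023.

\bibitem{Zhu}
J.~Zhu.
\newblock Dirichlet problem of quaternionic Monge--Amp\`ere equations.
\newblock {\em J. Differential Equations}, 262, 2017.

\end{thebibliography}
\end{document}
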